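# A contractive metric for every strictly hyperbolic system of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a strictly hyperbolic system $u_t+f(u)_x=0$ with $f\in C^{1,1}$, we construct a metric on functions of small total variation. It is equivalent to the $L^1$ distance, is defined in terms of Riemann problems only, and does not increase along pairs of solutions. No genuine nonlinearity or linear degeneracy is assumed. The proof also constructs the Lipschitz semigroup, without vanishing viscosity. The conclusion fails for $f\in C^{1,\alpha}$, $\alpha<1$.

## 1. Known results and the new theorem

We consider
$$u_t+f(u)_x=0,\qquad u\in\mathbb R^n, \tag{1.1}$$
for data in $L^1$ with small total variation.

**Genuinely nonlinear or linearly degenerate fields.** Bressan, Liu and Yang [12] constructed a stability functional for front tracking approximations. For $f\in C^4$, Colombo and Guerra [13] extended it to all pairs of functions with small variation. They proved that the extension is equivalent to the $L^1$ distance, non-increasing along the semigroup, and lower semicontinuous. Under the same structural hypothesis, contractive path metrics were developed in [7, 9, 10].

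**General fields.** Ancona and Marson [1] proved well-posedness for $2\times2$ systems in which genuine nonlinearity fails along a transversal curve. For arbitrary smooth strictly hyperbolic systems, Bianchini and Bressan [6] obtained a Lipschitz semigroup by vanishing viscosity. Bressan and De Lellis [11] proved that every Liu-admissible weak solution with values in its domain is one of its trajectories.

LeFloch [15] constructed decreasing weighted $L^1$ norms for a class of systems that are not genuinely nonlinear. His weights solve a backward adjoint problem along the two given solutions. Baitenov and Modena [2] recently constructed a quadratic interaction functional for general systems that is local in time. It is a functional of one solution and does not compare two.

For general systems I know of no stability functional defined without reference to the evolution. The metric $\sup_{t\ge0}\|S_tu-S_tv\|_{L^1}$ is contractive, but it uses the whole future and presupposes stability. We construct a functional that does neither.

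### The functional

Choose linear coordinates in which $Df(0)=\Lambda=\operatorname{diag}(\lambda_1^0,\dots,\lambda_n^0)$, with $\lambda^0_1<\dots<\lambda^0_n$. Write $u^i$ for the components, $|u|=\sum_i|u^i|$, and $\|\cdot\|$ for the $L^1$ norm.

Every small Riemann problem has a self-similar Liu-admissible solution, which we construct in Section 2 for $f\in C^{1,1}$. Across its $i$-th wave fan, $u^i$ is monotone and changes by an amount $\sigma^i$. Parametrize the fan by $s\in[0,1]$, affinely in $u^i$, and let $\lambda_i(s)$ be the speed.

A **profile** is a list of states $0=u_0,u_1,\dots,u_m=0$ with small total variation. Together with positions $x_1\le\dots\le x_m$, it defines a step function. Its **waves** are the triples $p=(\alpha,i,s)$ from the Riemann problems $(u_{\alpha-1},u_\alpha)$. They have speeds $\lambda_p$ and carry the measure $dp=|\sigma^i_\alpha|\,ds$.

Let $\mathcal A$ consist of the following unordered pairs of waves:

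- all pairs of the same family, including pairs within one jump;
- pairs of different families in which the faster wave has strictly smaller index $\alpha$.

For a bounded function $\xi$ on the waves, put
$$V=\int dp,\qquad Q=\iint_{\mathcal A}|\lambda_p-\lambda_q|\,dp\,dq,$$
$$M=\int|\xi_p|\,dp,\qquad P=\iint_{\mathcal A}\big(|\xi_p-\xi_q|+|\lambda_p\xi_q-\lambda_q\xi_p|\big)\,dp\,dq.$$
For a large constant $\kappa$, set
$$\Upsilon=V+\kappa Q,\qquad N(\xi)=e^{\kappa^2\Upsilon}(M+\kappa P). \tag{1.2}$$

A **move** $v\to v'$ keeps a profile fixed and changes the ordered positions from $x_\alpha$ to $x'_\alpha$. Its **cost** is $N(\xi)$, with $\xi_p=x'_\alpha-x_\alpha$.

Let $\mathcal D_\delta$ be the $L^1$ closure of the step functions that have a profile with $\Upsilon<\delta$. For $u,v\in\mathcal D_\delta$, let $\Xi_\eta(u,v)$ be the infimum of the total cost of finite sequences of moves $v_k\to v_k'$, $1\le k\le L$, which have $\Upsilon<10\delta$ and total gap
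$$\|u-v_1\|+\sum_{k<L}\|v_k'-v_{k+1}\|+\|v_L'-v\|<\eta .$$
Relaxing as in [13], define
$$\Xi(u,v)=\lim_{\eta\downarrow0}\Xi_\eta(u,v). \tag{1.3}$$

Finally, a **polygonal approximation** is a map $w:[0,T]\to L^1$ made of finitely many consecutive moves with $\Upsilon<\delta$, each traversed at constant speed. Its **residual** is
$$\mathcal R(w)=\int_0^T\!\!\int|\dot x_\alpha-\lambda_p|\,dp\,dt .$$

### Results

**Theorem 1.** *Let $f$ be of class $C^{1,1}$ near $0$, and let $Df(0)$ have $n$ distinct real eigenvalues. There are $\kappa,\delta_0,C_0>0$ such that the following holds for $0<\delta\le\delta_0$.*

*(a) $\Xi$ is a metric on $\mathcal D_\delta$, and*
$$(1-C_0\delta)\|u-v\|\le\Xi(u,v)\le(1+C_0\delta)\|u-v\|.$$
*In particular, $\Xi$ is Lipschitz continuous for the $L^1\times L^1$ norm.*

*(b) There is a unique semigroup $S$ on $\mathcal D_\delta$, Lipschitz in $(t,u)$, which on step functions is given for small times by juxtaposing the Riemann solutions. Its trajectories are weak solutions of (1.1), and*
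$$\Xi(S_tu,S_tv)\le\Xi(u,v)\qquad(u,v\in\mathcal D_\delta,\ t\ge0).$$

*(c) Every polygonal approximation $w$ and every $v\in\mathcal D_\delta$ satisfy*
$$\Xi(w(T),S_Tv)\le\Xi(w(0),v)+2\mathcal R(w).$$

*(d) For $\delta$ small enough, $S$ is the vanishing viscosity semigroup of [6] if $f$ is smooth, and it is the Standard Riemann Semigroup under the hypotheses of [13].*

**Theorem 2.** *For each $\alpha\in(0,1)$ there is a $2\times2$ system with $f\in C^{1,\alpha}$, strictly hyperbolic near $0$, for which no estimate $\|u(t)-v(t)\|\le L\|u(0)-v(0)\|$, $t\ge0$, holds. This is so even among piecewise constant Liu-admissible solutions with arbitrarily small total variation.*

Thus the three properties proved in [13] hold with no structural hypothesis on the fields. Lower semicontinuity is strengthened to Lipschitz continuity, and $C^4$ is lowered to the optimal Hölder class. To my knowledge, well-posedness for general $C^{1,1}$ fluxes is also new, as is a front tracking proof of $L^1$ stability for arbitrary strictly hyperbolic systems.

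Our $\Xi$ is a different functional from that of [13]. It is an infimum of explicit costs, and we do not obtain an analogue of their closed wave-measure formula.

### Sources of the method

Weighted path lengths come from [7, 9, 10]. The potential $Q$ is that of [4, 5], and $P$ is modelled on the area functionals used for the linearized viscous equation in [6]. We discretize wave strengths as Dafermos did [14], compare shock speeds as Liu did [16], and use non-physical fronts as in [3, 8].

The main new device is a front tracking scheme that uses the simplified Riemann solver at *every* interaction and corrects the error after a fixed delay. This scheme has finitely many fronts and depends continuously on the parameter along a path of initial data.

## 2. The Riemann problem

Multiply $f(u)-f(0)-\Lambda u$ by a cutoff at a small scale. This leaves $f$ unchanged near $0$ and keeps $\operatorname{Lip}(Df)$ bounded independently of the scale. We may therefore assume that $f$ is defined on $\mathbb R^n$ and $|Df-\Lambda|\le\nu$, with $\nu$ as small as needed. Constants $C$ depend only on $\Lambda$ and on the bound for $\operatorname{Lip}(Df)$. Constants $C_1$ may also depend on $\kappa$. Put $\hat\lambda=1+\max_i|\lambda_i^0|$.

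Let $\bar\lambda_i(u,v)$ and $\bar r_i(u,v)$ be the eigenvalues and eigenvectors of $\int_0^1Df(u+t(v-u))\,dt$, normalized by $\bar r_i^{\,i}=1$. They are symmetric and Lipschitz in $(u,v)$, and lie within $C\nu$ of $\lambda_i^0$ and $e_i$.

For $|\sigma|\le\nu$, the equation $v=u+\sigma\bar r_i(u,v)$ has a unique solution $v=H_i(u,\sigma)$, by contraction. We call $(u,v)$ an **$i$-jump** of strength $\sigma=v^i-u^i$ and speed $c_i(u,\sigma)=\bar\lambda_i(u,v)$. These are exactly the small Rankine–Hugoniot jumps of family $i$. The maps $H_i,c_i$ are Lipschitz, and $(v,u)$ is an $i$-jump with the same speed. We fix $i$ and mostly omit it.

Suppose $v^i=w^i$, $\beta\in\mathbb R$, and $\lambda,r$ are any values of $\bar\lambda_i,\bar r_i$. Then
$$|v-w|+|\beta|\le C\,|f(v)-f(w)-\lambda(v-w)-\beta r|. \tag{2.1}$$
Indeed, the vector on the right differs from $(\Lambda-\lambda^0_i)(v-w)-\beta e_i$ by at most $C\nu(|v-w|+|\beta|)$.

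**Lemma 2.1.** *Let $(u_0,u_1)$ and $(u_1,u_2)$ be $i$-jumps with strengths $\sigma',\sigma''$ and speeds $\lambda',\lambda''$. Let $\sigma=\sigma'+\sigma''$ satisfy $|\sigma|\le\nu$, and put $z=H(u_0,\sigma)$, $\lambda=c(u_0,\sigma)$. Then*
$$|z-u_2|+|\sigma\lambda-\sigma'\lambda'-\sigma''\lambda''|\le C|\sigma'\sigma''(\lambda'-\lambda'')| .$$

*Proof.* Put $g(u)=f(u)-\lambda'u$, $r=\bar r(u_0,z)$ and $r''=\bar r(u_1,u_2)$. The jump conditions give
$$g(z)-g(u_2)=(\sigma\lambda-\sigma'\lambda'-\sigma''\lambda'')\,r+\sigma''(\lambda''-\lambda')(r-r'').$$
Also $|r-r''|\le C(|\sigma'|+|z-u_2|)$. Apply (2.1) and absorb the term containing $|z-u_2|$. ∎

In particular,
$$\sigma(\lambda-\lambda')=\sigma''(\lambda''-\lambda')(1+O(\nu)),\qquad \sigma(\lambda-\lambda'')=\sigma'(\lambda'-\lambda'')(1+O(\nu)). \tag{2.2}$$

Fix a discrete set of **levels** for the coordinate $u^i$, and consider jumps whose end states lie on levels. A nonzero jump $(u,v)$ of speed $\lambda$ is **admissible** if
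$$c(u,z-u^i)\ge\lambda\quad\text{for all levels $z$ strictly between $u^i$ and $v^i$}. \tag{2.3}$$
By (2.2) with $\sigma'=v^i-u^i$ and $\sigma''=z-v^i$, this is equivalent to
$$c(v,z-v^i)\le\lambda\quad\text{for the same levels}. \tag{2.4}$$
A **fan** is a sequence of consecutive admissible jumps of one sign with strictly increasing speeds. In a **weak fan** the speeds are only non-decreasing.

**Lemma 2.2.** *If $u^i$ and $u^i+\sigma$ are levels, there is exactly one fan starting at $u$ with total strength $\sigma$. A weak fan becomes a fan when neighbours of equal speed are fused. Two consecutive admissible jumps of opposite signs have speeds $\lambda'\ge\lambda''$.*

*Proof.* Among the remaining levels up to $u^i+\sigma$, jump to the farthest one that minimizes the speed, and repeat. Each jump is admissible. By (2.2) the next speed is strictly larger, since otherwise a farther level would also be minimizing. This gives a fan.

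Conversely, let $w_0,\dots,w_m$ be a weak fan with speeds $\lambda_1\le\dots\le\lambda_m$. Backward induction on $k$, using (2.2), gives
$$c(w_{k-1},z-w_{k-1}^i)\ge\lambda_k\quad\text{for all remaining levels }z. \tag{2.5}$$
The inequality is strict if $z$ lies beyond $w_k^i$ and $\lambda_{k+1}>\lambda_k$. Hence fused jumps are admissible, and every fan is the one just constructed.

For the last claim, use (2.4) for the first jump if $|\sigma''|<|\sigma'|$, and (2.3) for the second if $|\sigma''|>|\sigma'|$. If $\sigma''=-\sigma'$, the speeds are equal. ∎

Write the levels as $u^i+\sigma s_k$, where $0=s_0\le\dots\le s_l=1$. On the subinterval of $[0,1]$ belonging to each jump of the fan, let $(r(s),\lambda(s))$ be the value of $(\bar r,\bar\lambda)$ for that jump. For $\sigma=0$, use $(\bar r,\bar\lambda)(u,u)$. Define
$$R=\int_0^1r\,ds,\qquad U(y)=u+\sigma\int_0^1r(s)\mathbf 1_{\lambda(s)<y}\,ds .$$
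The fan ends at $u+\sigma R$, and $U(x/t)$ is a weak solution. Regard $Y=(R,\lambda,U)$ as an element of $\mathbb R^n\times L^1(0,1)\times L^1(-\hat\lambda,\hat\lambda)$.

**Lemma 2.3.** *For two sets of parameters,*
$$\|Y-\tilde Y\|\le Cd,\qquad d=|u-\tilde u|+|\sigma-\tilde\sigma|+|\sigma|\max_k|s_k-\tilde s_k| .$$

*Proof.* Fix $I\subset\{0,\dots,l\}$ containing $0$ and $l$. Consider the chain of jumps, admissible or not, that starts at $u$ and stops at the levels indexed by $I$. Null jumps are allowed. Let $w_k$ be its states and $\phi=(r,\lambda)$ its step function. Since $\operatorname{TV}(\phi)\le C|\sigma|$,
$$\max_k|w_k-\tilde w_k|\le Cd+\nu\|\phi-\tilde\phi\|_{L^1},\qquad \|\phi-\tilde\phi\|_{L^1}\le Cd+C\max_k|w_k-\tilde w_k| .$$
So the estimate holds for the triple $Y_I$ of this chain.

Let $K_I$ be the set of parameters for which the chain has non-decreasing speeds and satisfies the inequality in (2.3) at each skipped index. The sets $K_I$ are closed. They cover the parameters with distinct $s_k$, by Lemma 2.2, and hence cover all parameters. On $K_I$, deleting null jumps gives a weak fan, so $Y=Y_I$.

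If a segment is covered by finitely many closed sets, and a function is $L$-Lipschitz on each of them, then it is $L$-Lipschitz on the segment. Apply this first with $(u,\sigma)$ fixed, and then with the $s_k$ fixed. ∎

To compare a partition of $[0,1]$ with a refinement, move each new point to a nearest old point. Lemma 2.3 shows that $Y$ changes by at most $C|\sigma|$ times the mesh. Hence $Y$ converges as the mesh tends to zero. We call the limit the **exact fan**. It is Lipschitz in $(u,\sigma)$. For $\sigma\in\varepsilon\mathbb Z$,
$$\text{the fan with levels $u^i+\varepsilon\mathbb Z$ has $Y$ within $C\varepsilon$ of the exact fan.} \tag{2.6}$$

The exact $U(x/t)$ is a weak solution of bounded variation. Passing to the limit in (2.5) gives $c(U(y),z-U^i(y))\ge y$ for almost every $y$ and all $z$ strictly between $U^i(y)$ and $u^i+\sigma$. Letting $y$ increase to a jump point gives (2.3) for all real intermediate $z$. This is Liu's admissibility condition.

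For $\sigma\in\mathbb R^n$ with $|\sigma|\le\nu$, let $W(u,\sigma)$ be the end state of the successive exact fans of families $1,\dots,n$. The map $\sigma\mapsto W(u,\sigma)-u-\sigma$ is $C\nu$-Lipschitz. So for $|v-u|\le\nu/2$, the equation $W(u,\sigma)=v$ has a unique solution $\sigma=E(u,v)$. The map $E$ is Lipschitz, and
$$|E(u,v)-(v-u)|\le C\min\{\nu,|u|+|v|\}\,|v-u|. \tag{2.7}$$
These fans form the Riemann solution $U$ used in Section 1. For every $\gamma\in\mathbb R$,
$$|f(v)-f(u)-\gamma(v-u)|+\int_{\mathbb R}|U(y)-u-(v-u)\mathbf 1_{y>\gamma}|\,dy\le C\int|\lambda_p-\gamma|\,dp. \tag{2.8}$$
For discrete fans this follows by summing over the jumps, and it passes to the limit.

## 3. Interactions

Fix a mesh $\varepsilon>0$. A **physical front** is an $i$-jump $(u,v)$ with strength in $\varepsilon\mathbb Z$ that is admissible for the levels $u^i+\varepsilon\mathbb Z$. By (2.6), if it has strength $\sigma$ and speed $\lambda$, its exact Riemann solution satisfies
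$$|E(u,v)-\sigma e_i|\le C\varepsilon|\sigma|,\qquad\|\lambda_i(\cdot)-\lambda\|_{L^1(0,1)}\le C\varepsilon. \tag{3.1}$$
A **non-physical front** is any pair of states, possibly equal. Its speed is $\hat\lambda$.

A **word** is a finite sequence of consecutive fronts whose physical strengths satisfy $\sum|\sigma_\alpha|\le\nu$. Its **charge** is $\sum\sigma_\alpha e_{i_\alpha}$, summed over the physical fronts.

Given two end states and a charge $\sigma$, the **normal word** starts at the left state. It consists of the fans of strengths $\sigma^1,\dots,\sigma^n$, followed by one non-physical front leading to the right state. Lemma 2.2 gives:

> **(U)** Up to a null non-physical front, a word with strictly increasing speeds is the normal word determined by its end states and charge.

A **reduction** replaces two adjacent fronts with speeds $\lambda'\ge\lambda''$ by the normal word with the same end states and charge.

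Consider a reduction of $(u_0,u_1)$, $(u_1,u_2)$ in which the second front is physical. If the first is non-physical, let $|\sigma'|$ denote any number with $|u_1-u_0|\le2|\sigma'|\le2\nu$. Put
$$q_{\rm in}=|\sigma'\sigma''|(\lambda'-\lambda''),\qquad q_{\rm out}=\sum|\sigma_\alpha\sigma_\beta||\lambda_\alpha-\lambda_\beta|,\qquad J=q_{\rm in}-q_{\rm out}.$$
The sum is over unordered pairs of outgoing physical fronts of the same family.

Let $\rho:\mathbb R^n\to\mathbb R^n$ satisfy $\|\rho-\mathrm{id}\|_{C^2}\le\nu$. Write $\pi_{\rm in}$ and $\pi_{\rm out}$ for the total jumps of $\rho$ across the incoming and outgoing non-physical fronts.

**Lemma 3.1.** *We have $J\ge0$ and $|\pi_{\rm out}-\pi_{\rm in}|\le CJ$. For each family $i\le n$ and each affine function $\ell$,*
$$\sum_{\text{outgoing $i$-fronts}}|\sigma|\,|\ell(\lambda)|\le\sum_{\text{incoming $i$-fronts}}|\sigma|\,|\ell(\lambda)|+C|\ell'|J. \tag{3.2}$$
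*Two physical fronts of the same family and sign produce exactly one physical front.*

*Proof.* **Different families, including a non-physical first front.** Put $D=|\sigma'\sigma''|$. Each incoming physical front is a fan. It is replaced by the fan of the same strength whose left state has moved by at most $C$ times the strength of the other front.

By Lemma 2.3, its vector jump changes by at most $CD$, and so does the jump of $\rho$ across it. The strength-weighted change of its speeds is also at most $CD$. This gives both estimates with $D$ in place of $J$, and gives $q_{\rm out}\le C\nu D$. Strict hyperbolicity gives $q_{\rm in}\ge D/C$. Hence $D\le CJ$.

**Same family, same sign.** Use the notation of Lemma 2.1. We claim that $(u_0,z)$ is admissible. For a level $y$ not beyond $u_1^i$, we have $c(u_0,y-u_0^i)\ge\lambda'\ge\lambda$. For a level beyond $u_1^i$, (2.4), Lemma 2.1 and (2.2) give
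$$c(z,y-z^i)\le\lambda''+C|\sigma'\sigma''|(\lambda'-\lambda'')\le\lambda''+\frac{\sigma'}{2\sigma}(\lambda'-\lambda'')\le\lambda .$$
The equivalence of (2.3) and (2.4) holds level by level, so the claim follows. Thus $q_{\rm out}=0$, and Lemma 2.1 gives the estimates.

**Same family, opposite signs, $|\sigma'|\ge|\sigma''|$.** Let the outgoing fan have states $u_0=w_0,\dots,w_m$, strengths $\sigma_k$ and speeds $\lambda_k$. Admissibility of the first incoming front gives $\lambda_k\ge\lambda_1\ge\lambda'$. Put
$$\mu_k=|\sigma_k|(\lambda_k-\lambda'),\quad\mu=|\sigma''|(\lambda'-\lambda''),\quad d_k=|\sigma'|-\sum_{j<k}|\sigma_j|,\quad D=\sum_k\mu_kd_k .$$
With $g(u)=f(u)-\lambda'u$, $r_k=\bar r(w_{k-1},w_k)$ and $r''=\bar r(u_1,u_2)$, we have
$$g(w_m)-g(u_2)=\operatorname{sgn}(\sigma')\Big(\sum_k\mu_kr_k-\mu r''\Big).$$
Since $d_k=|\sigma''|+\sum_{j\ge k}|\sigma_j|$, we also have $|r_k-r''|\le C(d_k+|w_m-u_2|)$. Thus (2.1) gives
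$$|w_m-u_2|+\Big|\sum_k\mu_k-\mu\Big|\le CD .$$
It follows that
$$q_{\rm out}\le\sum_k\mu_k(|\sigma'|-d_k)\le|\sigma'|\mu+C\nu D-D\le q_{\rm in}-D/2,$$
so $D\le2J$. Moreover,
$$\sum_k|\sigma_k||\ell(\lambda_k)|\le(|\sigma'|-|\sigma''|)|\ell(\lambda')|+|\ell'|(\mu+CD).$$
Since $|\ell'|\mu\le|\sigma''|(|\ell(\lambda')|+|\ell(\lambda'')|)$, this proves (3.2).

**Same family, opposite signs, $|\sigma'|<|\sigma''|$.** The reflection $x\mapsto-x$, $f\mapsto-f$ preserves admissibility, by (2.4). The previous case therefore gives a number $D\ge0$ and a fan that *ends* at $u_2$ and starts within $CD$ of $u_0$. This fan satisfies (3.2) with $D$ in place of $J$, and its pair sum is at most $q_{\rm in}-D/2$.

Move its left state to $u_0$. By Lemma 2.3 the right state changes by at most $CD$, and the strength-weighted change of speeds is at most $C\nu D$. Hence $J\ge D/4$, and the estimates follow. ∎

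If two adjacent physical fronts have equal speeds, then $J=0$. Taking $\ell(\lambda)=\lambda-\lambda'$ in (3.2) and iterating gives:

> **(F)** Consecutive fronts of equal speed fuse to a single front of that speed, or to nothing.

**Lemma 3.2.** *A given word admits only finitely many sequences of reductions.*

*Proof.* Measure physical strengths in units of $\varepsilon$. For a front $\alpha$, let $m_\alpha$ be the total absolute physical strength on $\alpha$ and to its right. Order the following triple of non-negative integers lexicographically:
$$\Big(\sum_{\rm physical}|\sigma_\alpha|,\ \sum_{\substack{\alpha<\beta\ {\rm physical}\\ i_\alpha>i_\beta}}|\sigma_\alpha\sigma_\beta|,\ \sum_{\text{all fronts}}2^{m_\alpha}\Big).$$
A cancellation decreases the first entry. A crossing of two physical families preserves the first and decreases the second. All other reductions preserve the first two entries and decrease the third:

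- Two physical fronts of the same family and sign give one physical and one non-physical front, so the second power of $2$ decreases.
- A non-physical front crossing a physical one replaces $2\cdot2^m$ by a sum of distinct powers not exceeding $2^m$.
- Two non-physical fronts become one.

So every sequence terminates. Each word has finitely many possible reductions, and König's lemma concludes the proof. ∎

## 4. Front tracking with delayed corrections

Fix consecutive moves $v_0\to v_1\to\dots\to v_L$ whose profiles have total variation at most $40\delta$. Fix also a time horizon $T^*$. Let $h>0$ be small. Constants in $O(h)$ may depend on the fixed data and on $\kappa$.

### 4.1 The scheme

Let $\mathcal S$ be the smallest set that contains the states of these profiles and is closed under all $H_i(\cdot,\sigma)$ with $\sigma$ rational. It is countable. Choose $\rho$ with
$$\|\rho-\mathrm{id}\|_{C^2}\le\nu,\qquad\rho(\mathcal S)\subset\mathbb Q^n .$$
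To obtain it, enumerate $\mathcal S$. Correct the value at the $j$-th point by a bump of $C^2$ norm at most $2^{-j}\nu$ that vanishes at the earlier points.

On the time strip $[kh,(k+1)h)$ we use a rational mesh $\varepsilon_k$, chosen in Lemma 4.2. The meshes satisfy $\varepsilon_0\le h$ and $\varepsilon_k/\varepsilon_{k+1}\in\{2,3,\dots\}$. In particular $\sum\varepsilon_k\le2h$.

An **order** is a vector $a\in\mathbb Q^n$, carried by a non-physical front and **due** at a specified time. It is an instruction to create physical fronts of total charge $a$.

**Initial data.** Take one of the given profiles, with positions $x_\alpha$. Regard all its jumps as non-physical fronts arriving from $t<0$. For each jump, fix $\sigma_\alpha^*\in\mathbb Q^n$ within $h$ of $E(u_{\alpha-1},u_\alpha)$. Given $t_*\in[0,h]$, let this front carry two orders:
$$\sigma^*_\alpha\ \text{ due at time }t_*,\qquad\rho(u_\alpha)-\rho(u_{\alpha-1})-\sigma_\alpha^*\ \text{ due at time }h. \tag{4.1}$$
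Let $\mathsf a_0$ be the atomic measure on the $(t,x)$ plane that places these orders at their due points.

**Evolution.** Fronts travel at their own speeds. An **event** is a point with $t\ge0$ where fronts meet, an order is due, or a physical front reaches a time $kh$. At the events of a given time we perform the following operations, in this order.

1. *Refinement.* If $t=kh$, replace each physical front by the normal word of mesh $\varepsilon_k$ with the same end states and charge.
2. *Execution.* For each due order $a$, remove the order and replace its carrier by the normal word with the same end states and charge $a$.
3. *Reduction.* At each event, perform reductions until the speeds are strictly increasing.

Each single operation produces one non-physical front. That front inherits the pending orders of the fronts replaced. It also receives the new order
$$a+\pi_{\rm out}-\pi_{\rm in},\quad\text{due after a delay }h, \tag{4.2}$$
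where $a=0$ unless the operation is an execution. Null non-physical fronts are kept for bookkeeping.

By (4.1) and (4.2), the jump of $\rho$ across a non-physical front always equals the sum of its pending orders. Hence
$$|\text{jump of a non-physical front}|\le2\sum_{\text{its orders}}|a|. \tag{4.3}$$

**The family of data.** We run the scheme for a one-parameter family of data, with parameter $\theta$. On a unit interval $I_k$, traverse the $k$-th move affinely, with $t_*=0$.

Between $I_k$ and $I_{k+1}$, insert two unit **junction intervals** on which the function $v_k$ is fixed. On the first, use the profile of move $k$ and raise $t_*$ affinely from $0$ to $h$. On the second, use the profile of move $k+1$ and lower $t_*$ to $0$.

When $t_*=h$, the measure $\mathsf a_0$ depends only on the initial function, not on the profile representing it. So the initial function and $\mathsf a_0$ agree at the common endpoints of all these intervals.

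### 4.2 Estimates for one operation

A **system of shifts** assigns a number $\xi$ to each front, and a pair $(\tau,\zeta)$ to each event and due point, subject to two rules.

- Each front of speed $\lambda$ through such a point has $\xi=\zeta-\lambda\tau$. This includes fronts that exist only between two operations there.
- An order's due point has the same pair as the point where it was issued.

The zero assignment is always allowed. Write $\omega=|\tau|+|\zeta|$. Two fronts through one event satisfy
$$|\xi-\xi'|+|\lambda\xi'-\lambda'\xi|=\omega|\lambda-\lambda'|. \tag{4.4}$$
This identity is the reason for the form of $P$.

For a configuration of the scheme, put
$$V=\sum_{\rm physical}|\sigma|,\qquad M=\sum_{\rm physical}|\sigma||\xi|,\qquad B=\sum_{\rm orders}|a|,\qquad Z=\sum_{\rm orders}|a|\,\omega,$$
where $\omega$ in $Z$ is evaluated at the due point.

Define $Q$ and $P$ as in Section 1, with the physical fronts as waves. In these two sums, also count each order as a wave of family $n+1$ and strength $|a|$, with the position, speed and shift of its carrier. Pairs of two orders are omitted. Finally, let
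$$G=V+KB+\kappa Q,\qquad F=M+KZ+\kappa P .$$

**Lemma 4.1.** *There are $K,\kappa,\delta_1$, independent of the data and meshes, such that the following holds whenever $G\le\delta_1$ and $h$ is small.*

*(i) Reductions and executions increase neither $G$ nor $e^{\kappa^2G}F$. The new order is at most $C$ times the decrease of $G$.*

*(ii) The refinements at time $kh$ increase $G$ by at most $C_1\varepsilon_{k-1}$, and issue orders of total size at most $C\varepsilon_{k-1}$. If $\tau=-b$ at all these events, they multiply $F+|b|$ by at most $1+C_1\varepsilon_{k-1}$.*

*(iii) Regard the states of the configuration as a profile, and give each exact wave the shift of its front. Then the quantities (1.2) satisfy*
$$\Upsilon\le G+C_1h,\qquad N(\xi)\le(1+C_1h)\,e^{\kappa^2G}F .$$

*Proof.* Write $\bar V=V+B$ and $\bar M=M+Z$. The carrier of an order has $|\xi|\le C\omega$.

(i) Reducing two non-physical fronts changes none of the quantities. For any other reduction, apply Lemma 3.1. If the first front is non-physical, take $|\sigma'|$ to be the total size of its orders, as (4.3) permits.

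The terms of $Q$ between participating waves decrease by $J$. By (4.4), those of $P$ decrease by $\omega J$.

Let $q$ be a non-participating wave. Whether it is paired with a participating $i$-wave depends only on $q$ and $i$. Apply (3.2) to the affine functions
$$\zeta-\lambda\tau,\qquad\lambda-\lambda_q,\qquad\zeta-\lambda\tau-\xi_q,\qquad\lambda\xi_q-\lambda_q(\zeta-\lambda\tau).$$
The new order has size at most $CJ$. We obtain
$$\begin{aligned}&\Delta V\le0,&&\Delta B\le CJ,&&\Delta Q\le-J+C\bar VJ,\\&\Delta M\le C\omega J,&&\Delta Z\le C\omega J,&&\Delta P\le-\omega J+C(\omega\bar V+\bar M)J .\end{aligned} \tag{4.5}$$

Now execute an order of size $A=|a|$. The jump of $\rho$ across the new fans is $a+O(\nu A)$, so the new order (4.2) has size at most $A/2$. Therefore
$$\begin{aligned}&\Delta V\le CA,&&\Delta B\le-A/2,&&\Delta Q\le C\bar VA,\\&\Delta M\le C\omega A,&&\Delta Z\le-\omega A/2,&&\Delta P\le C(\omega\bar V+\bar M)A .\end{aligned} \tag{4.6}$$

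Take $C\ge1$ large enough for (4.5), (4.6) and their use in (iii). Choose
$$K=2C+4,\qquad\kappa=(K+1)C+2,\qquad\delta_1=\min\{\nu/8,\,1/(C\kappa)\}.$$
Then (4.5) gives $\Delta G\le-J$ and $\Delta F\le\kappa^2JF$. Estimate (4.6) gives the same with $A$ in place of $J$. Since $e^{-x}(1+x)\le1$, part (i) follows.

(ii) By (2.6), refining a front of strength $\sigma$ produces an order and a strength-weighted change of speeds, each at most $C\varepsilon_{k-1}|\sigma|$. At that event $\omega\le C(|\xi|+|b|)$. Hence
$$\Delta G\le C_1\varepsilon_{k-1}|\sigma|,\qquad\Delta F\le C_1\varepsilon_{k-1}|\sigma|(|\xi|+|b|+F).$$
Sum over the fronts.

(iii) Replace the non-physical fronts one at a time by their exact waves, and delete their orders. Suppose the orders on one front have total size $A$ and contribute $Z'$ to $Z$. Then $A|\xi|\le CZ'$. By (4.3) and (2.7), the new waves have total strength at most $4A$. Thus (4.6) holds with $\omega A$ replaced by $Z'$, and neither $G$ nor $e^{\kappa^2G}F$ increases.

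Next replace the physical fronts by their exact waves. By (3.1), this changes $G$ by at most $C_1h$ and $F$ by at most $C_1hF$. The resulting values of $G$ and $e^{\kappa^2G}F$ are $\Upsilon$ and $N(\xi)$. ∎

This fixes $\kappa$. Before time $0$ we have $V=Q=0$ and $B\le C\delta+O(h)$. So, for $\delta$ and then $h$ small, Lemma 4.1 with zero shifts keeps $G<\delta_1$ throughout the construction. In particular, all operations are defined.

### 4.3 Finiteness and continuity

**Lemma 4.2.** *The meshes can be chosen independently of $\theta$ so that the scheme defines a function $w^\theta$ up to time $T^*$. The parameter range splits into finitely many points and open intervals. On each such interval the same operations occur, the states and speeds are constant, and all event coordinates are affine in $\theta$.*

*Proof.* We show by induction that, before time $kh$, the number of operations is bounded and all words and order values belong to finite sets independent of $\theta$.

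The orders due in $[kh,(k+1)h)$ are initial orders or were issued before time $kh$. So their number is bounded, and they take finitely many rational values. Choose $\varepsilon_k$, subject to the stated conditions, so that all these values lie in $\varepsilon_k\mathbb Z^n$.

In this strip, the word of all fronts undergoes one round of refinements and a bounded number of executions. In between it undergoes only reductions. Lemma 3.2 therefore bounds the number of operations and leaves finitely many possible words. All states lie in $\mathcal S$, so the new orders are rational. This completes the induction.

The initial positions and due points are piecewise affine in $\theta$. On an interval where the history so far is fixed and affine, the next event is found by comparing finitely many affine functions of $\theta$. Subdivide accordingly. Since the number of events is bounded, the resulting partition is finite. ∎

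**Lemma 4.3.** *The map $\theta\mapsto w^\theta$ is continuous into $C([0,T^*];L^1)$.*

*Proof.* Call a **network** a piecewise constant function of $(t,x)$, $t<T^*$, with finitely many jump segments and total physical strength at most $\nu$ at each time. We require each segment to be a front for the current mesh, travelling at its own speed. For $t<0$, the network is the initial function transported at speed $\hat\lambda$.

To a network associate the atomic measures
$$\mathsf a=\sum_X(\text{outgoing charge}-\text{incoming charge})\,\delta_X,\qquad\mathsf p=\sum_X(\pi_{\rm out}-\pi_{\rm in})\,\delta_X,$$
where $X$ runs over the points of the plane. Let $\mathcal T$ be translation by $(h,\hat\lambda h)$. Summing (4.2) over the operations at each point shows that $w^\theta$ satisfies
$$\mathsf a=\mathsf a_0+\mathcal T(\mathsf a+\mathsf p)\qquad\text{on }\{t<T^*\}. \tag{4.7}$$

*The initial function and $\mathsf a_0$ determine at most one network satisfying (4.7).* Suppose two such networks agree before time $t$. By (4.7), their measures $\mathsf a$ agree at time $t$. So at each point of that time their outgoing words have the same end states and charge. The speeds in an outgoing word increase strictly, so the words agree by (U). The networks thus agree slightly beyond $t$, and uniqueness follows.

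Now let $\theta$ tend to an endpoint $\theta_0$ of an interval from Lemma 4.2. Every front segment converges, possibly to a point, while its states and speed stay fixed. Limiting segments that overlap have equal speeds, and they fuse by (F). So the limit function is a network.

Both $\mathsf a$ and $\mathsf p$ are finite sums, over segments, of fixed vectors times $\delta_{\rm start}-\delta_{\rm end}$. Charges and jumps of $\rho$ add under fusion. Hence these measures converge to the corresponding measures of the limit network, and (4.7) passes to the limit. By uniqueness, the limit is $w^{\theta_0}$.

This gives convergence in $L^1([0,T^*]\times\mathbb R)$. The maps $t\mapsto w^\theta(t)\in L^1$ are uniformly Lipschitz, so the convergence is uniform in $t$. ∎

## 5. Two consequences of the scheme

**Proposition 5.1 (transport of paths).** *Let $v_0\to\dots\to v_L$ be as in Section 4, and let $T_0,\dots,T_L\ge0$ with $T_0=T_L=0$. Suppose move $k$ has displacements $d_\alpha$ and has $\Upsilon=\Upsilon_k$. Put*
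$$N_k=N(\xi),\qquad\xi_p=d_\alpha+(T_k-T_{k-1})\lambda_p .$$
*For small $h$ there is a finite sequence of moves from $v_0$ to $v_L$, with total gap $O(h)$, divided into $L$ blocks. The moves of block $k$ have $\Upsilon\le\Upsilon_k+O(h)$ and total cost at most $N_k+O(h)$.*

*Proof.* Take $T^*>\max T_k$. Let $T(\theta)$ go affinely from $T_{k-1}$ to $T_k$ on $I_k$, and let it be constant on the junction intervals. Consider the curve
$$\Gamma(\theta)=w^\theta(T(\theta)).$$
It joins $v_0$ to $v_L$ and is continuous by Lemma 4.3. Refine the partition of Lemma 4.2 so that $T(\theta)$ has a fixed order relation to each event time. Then $\Gamma$ traverses one move on each interval of the partition. Its profile is the configuration after all operations at times up to and including $T(\theta)$.

Fix such an interval and put $b=T'(\theta)$. To a front $x=y(\theta)+\lambda t$, and to an event or due point $(t_X(\theta),x_X(\theta))$, assign
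$$\xi=y'+b\lambda,\qquad(\tau,\zeta)=(t_X'-b,\ x_X').$$
Differentiating $x_X=y+\lambda t_X$ gives $\xi=\zeta-\lambda\tau$. The delay is constant, so this is a system of shifts. At refinements $\tau=-b$. Moreover, $\xi$ is exactly the $\theta$-velocity of the front in $\Gamma(\theta)$.

*On $I_k$.* At time $0$, execute the orders $\sigma_\alpha^*$. Each resulting non-physical front carries two orders due at time $h$. Replace them by their sum. This preserves (4.3) and (4.7), so it does not change $w^\theta$. The sum is the jump of $\rho$ across the front, which is $O(h)$ by (2.6) and the choice of $\sigma^*_\alpha$.

The physical fronts from $x_\alpha$ have shifts $d_\alpha+b\lambda$. Hence, at this stage, (2.6) gives
$$G=\Upsilon_k+O(h),\qquad e^{\kappa^2G}F=N_k+O(h).$$
Lemma 4.1 and $\sum\varepsilon_j\le2h$ now show that the profile of $\Gamma(\theta)$ has $\Upsilon\le\Upsilon_k+O(h)$. They also show that the cost of $\Gamma$ per unit of $\theta$ is at most $N_k+O(h)$. Integrating over $I_k$ gives block $k$.

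*On a junction interval.* Here $b=0$ and the initial positions are fixed. The initial due points move at speed $O(h)$, so $F=O(h)$ initially. By Lemma 4.1, this part of $\Gamma$ has cost $O(h)$.

By (2.7), every move satisfies
$$\|v-v'\|\le\sum_\alpha|u_\alpha-u_{\alpha-1}|\,|x_\alpha'-x_\alpha|\le2M\le2N. \tag{5.1}$$
Discarding the junction intervals therefore leaves a total gap $O(h)$. ∎

**Proposition 5.2 (consistency).** *Let $u$ be a step function with a profile satisfying $\Upsilon<\delta$, and let $T>0$. For small $h$, the scheme gives a polygonal approximation $w$ on $[0,T]$ with $w(0)=u$ and $\mathcal R(w)=O(h)$.*

*Proof.* Run the scheme with $t_*=0$. As in the previous proof, the profiles of $w$ have $\Upsilon\le\Upsilon(u)+O(h)<\delta$.

By (3.1), the physical fronts contribute $O(h)$ to the residual. By (4.3), the non-physical fronts contribute at most $C\int_0^TB\,dt$. Every order is pending for a time at most $h$. By Lemma 4.1(i) and (ii), the total size of all orders is bounded independently of $h$. Hence $\int_0^T B\,dt=O(h)$. ∎

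## 6. Proof of Theorem 1

**Part (a).** We have $Q\le CV^2$ and $P\le CVM$. Together with (2.7), this gives $\operatorname{TV}\le2\Upsilon$. For profiles with $\operatorname{TV}\le40\delta$ and $\delta$ small, it also gives
$$\Upsilon\le2\operatorname{TV},\qquad M\le N\le(1+C_1\delta)M\le2M. \tag{6.1}$$
For these profiles, the factor $2$ in (5.1) improves to $1+C\delta$. This proves the lower bound for $\Xi$.

Given step functions $v,v'$, let $y$ run from left to right in
$$v'\mathbf 1_{x<y}+v\mathbf 1_{x\ge y}.$$
We call this a **splice**. It is a finite sequence of moves from $v$ to $v'$ in which only the jump at $y$ moves. Its profiles have variation at most $\operatorname{TV}(v)+\operatorname{TV}(v')$, because both functions vanish at infinity. If this sum is at most $40\delta$, then (2.7) and (6.1) bound the cost by $(1+C_1\delta)\|v-v'\|\le2\|v-v'\|$.

If $v,v'$ have $\Upsilon<\delta$, the splice has $\Upsilon<8\delta$. Approximating elements of $\mathcal D_\delta$ by such step functions proves the upper bound.

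Reversing moves gives symmetry. Concatenation gives $\Xi_{2\eta}(u,w)\le\Xi_\eta(u,v)+\Xi_\eta(v,w)$, and hence the triangle inequality.

**The main estimate.** We claim that any two polygonal approximations on $[0,T]$ satisfy
$$\Xi(w(T),\tilde w(T))\le\Xi(w(0),\tilde w(0))+2\mathcal R(w)+2\mathcal R(\tilde w). \tag{6.2}$$

Choose moves from $w(0)$ to $\tilde w(0)$ with $\Upsilon<10\delta$, total gap less than $\eta$, and cost at most $\Xi(w(0),\tilde w(0))+\eta$. Fill the gaps by splices. These have variation at most $40\delta$ and total cost at most $2\eta$.

Apply Proposition 5.1 to the following path, with the indicated times $T_k$.

1. Follow $w$ backwards from $w(T)$ to $w(0)$, assigning to $w(t)$ the time $T-t$.
2. Follow the chosen moves and splices, with constant time $T$.
3. Follow $\tilde w$ from $\tilde w(0)$ to $\tilde w(T)$, assigning to $\tilde w(t)$ the time $T-t$.

On a move of duration $\Delta t$ in the first or third part, $\xi_p=\pm\Delta t\,(\dot x_\alpha-\lambda_p)$. By (6.1), the corresponding $N_k$ add up to at most $2\mathcal R(w)+2\mathcal R(\tilde w)$. In the second part, $N_k$ is the original cost.

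Discard the blocks that come from splices. By (5.1), the total gap is then at most $4\eta+O(h)$. For small $h$, all remaining moves have $\Upsilon<10\delta$. Letting $h\to0$ gives
$$\Xi_{5\eta}(w(T),\tilde w(T))\le\Xi(w(0),\tilde w(0))+\eta+2\mathcal R(w)+2\mathcal R(\tilde w).$$
Letting $\eta\to0$ proves (6.2).

**Existence, contraction, and part (c).** Let $u\in\mathcal D_\delta$. Proposition 5.2 gives polygonal approximations $w_m$ on $[0,m]$ with $w_m(0)\to u$ and $\mathcal R(w_m)\to0$. By (6.2) and (a), the sequence $w_m(t)$ is Cauchy in $L^1$, locally uniformly in $t$. Every sequence of polygonal approximations with these two properties has the same limit. Call it $S_tu\in\mathcal D_\delta$.

Applying this uniqueness to $w_m(s+\cdot)$ gives $S_{t+s}=S_tS_s$. Passing to the limit in (6.2) gives the contraction property and (c).

The fronts of $w_m$ have speeds of modulus at most $\hat\lambda$, so $\|S_tu-S_su\|\le2\delta\hat\lambda|t-s|$. By (2.8), the measure $\partial_tw_m+\partial_xf(w_m)$ has mass at most $C\mathcal R(w_m)$. So the limit is a weak solution. Its values are $O(\delta)$, so the cutoff of $f$ has no effect.

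**Riemann problems.** Let $u\in\mathcal D_\delta$ be a step function. Its profile with distinct jump positions has $\operatorname{TV}\le2\delta$, and hence $\Upsilon<5\delta$. The limit $S_tu$ does not change when $\delta$ is enlarged. After decreasing $\delta_0$, we may therefore work with $5\delta$.

Replace each jump of $u$ by a normal word of mesh $\varepsilon$ whose charge is within $n\varepsilon$ of the exact strengths. Let the fronts travel for a short time, independent of $\varepsilon$, during which none meet. The non-physical jumps are $O(\varepsilon)$. By (2.6) and (3.1), for small $\varepsilon$ this is a polygonal approximation with residual $O(\varepsilon)$, and it converges to the juxtaposed Riemann solutions. By (c), these equal $S_tu$.

**Uniqueness and part (d).** Let $\hat S$ be a Lipschitz semigroup, with constant $\hat L$, on a closed domain containing $\mathcal D_\delta$. Suppose it has the same short-time behaviour on step functions. The standard error formula [8, Theorem 2.9] states that every Lipschitz curve $w$ in the domain satisfies
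$$\|w(T)-\hat S_Tw(0)\|\le\hat L\int_0^T\liminf_{s\downarrow0}\frac{\|w(t+s)-\hat S_sw(t)\|}{s}\,dt .$$
The fronts of $w_m$ have distinct positions except at finitely many times. So by (2.8), the right side for $w_m$ is at most $C\hat L\,\mathcal R(w_m)$. Hence $\hat S=S$ on $\mathcal D_\delta$. This completes (b).

For smooth $f$, the semigroup of [6] is Lipschitz, and its domain contains $\mathcal D_\delta$ for small $\delta$. Our juxtaposed Riemann solutions are Liu-admissible weak solutions in that domain. They are therefore its trajectories, by the theorem of [11] quoted in Section 1.

Under the hypotheses of [13], Liu's Riemann solution is Lax's, and the Standard Riemann Semigroup has the required short-time behaviour by definition. In both cases, uniqueness gives (d). ∎

## 7. Proof of Theorem 2

Write the state as $(y,z)$. Choose $\varphi$ positively homogeneous of degree $1+\alpha$ and smooth away from the origin, with
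$$\varphi(0,z)=0,\qquad\varphi(y,z)=y^\alpha z\quad\text{for }|z|\le y .$$
The flux $f(y,z)=(0,\ z+\varphi(y,z))$ is $C^{1,\alpha}$. Its characteristic speeds are $0$ and $1+\varphi_z$, so it is strictly hyperbolic near $0$.

Fix a small $\delta>0$. For $0<\varepsilon<\delta$, put
$$m=\lfloor\delta/\varepsilon\rfloor,\qquad c=1+\varepsilon^\alpha,\qquad z_0=\varepsilon\sum_{k=1}^m\mathbf 1_{[-2k,-2k+1]} .$$
Let $u=(0,z_0(x-t))$ and $v=(\varepsilon\mathbf 1_{[0,1]},z)$, where
$$z(t,x)=\begin{cases}z_0(x-t),&x<0,\\ c^{-1}z_0(x/c-t),&0<x<1,\\ z_0(x-1+1/c-t),&x>1 .\end{cases}$$

In each region the equation for $z$ is linear, and the flux is continuous across $x=0$ and $x=1$. So $u$ and $v$ are weak solutions, with total variation $O(\delta)$. At every jump, the speed is constant along the Hugoniot arc between the two states. Thus both solutions are Liu-admissible.

Initially $\|u(0)-v(0)\|=\varepsilon$. Once all pulses have passed $x=1$, each pulse of $v$ is displaced by $1-1/c$ from the corresponding pulse of $u$. At such a time,
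$$\frac{\|u(t)-v(t)\|}{\|u(0)-v(0)\|}\ge2m\Big(1-\frac1c\Big)\sim2\delta\,\varepsilon^{\alpha-1}\longrightarrow\infty\qquad(\varepsilon\to0).\qquad∎$$
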